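# Linear inequalities for families of pointed curves are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cone of divisors on $\overline M_{g,n}$ that have non-negative degree on every complete one-parameter family of stable curves with smooth general member. For $n=0$ this cone is cut out by finitely many explicit inequalities, by work of Cornalba–Harris and Moriwaki. Our main result is that, in characteristic zero, there is an $n_0$ such that for each fixed $g\ge 0$ and $n\ge n_0$ no algorithm decides membership in it. More precisely, every recursively enumerable set is the set of $m$ for which a divisor $D_0+mD_1+m^2D_2$ lies outside such a cone. We also show that the nef cone of every projective variety over $\overline{\mathbb Q}$ is a linear section of the genus zero cone for some $n$. The proof defines the positive integers by strict inequalities between heights, using a discrete Painlevé equation and a hyperbolic analogue of it.

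## §0 Introduction and Statement of Results

Much of what is known about positivity on the moduli space of stable curves comes from linear inequalities among the invariants of one-parameter families. Following [GibneyKeelMorrison02], call a divisor $D$ on $\overline M_{g,n}$ *nef outside the boundary* if $D\cdot C\ge0$ for every irreducible curve $C$ meeting $M_{g,n}$. These divisors form a closed convex cone, which we denote by $\operatorname{Nef}^\circ(\overline M_{g,n})$. Its elements are the linear inequalities among $\lambda$, the $\psi_i$ and the boundary classes that hold for all families with smooth general member.

**0.1 Question.** *Which divisors on $\overline M_{g,n}$ are nef outside the boundary?*

This is the inductive step in Mumford's problem of describing the ample cone. By the product decomposition of the strata [GibneyKeelMorrison02, 1.1], a divisor is nef iff its pullback to each factor of each stratum is nef outside the boundary of that factor.

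For $n=0$ the answer is known. Building on [CornalbaHarris88], Moriwaki showed that for $g\ge3$ the cone is spanned by the boundary divisors and one further class [Moriwaki98], [Moriwaki02]. For $g\ge1$ and all $n$, Gibney, Keel and Morrison found a finite list of sufficient conditions [GibneyKeelMorrison02, 3.3]. They used it to reduce to genus zero the F-conjecture, according to which the one-dimensional strata generate the Mori cone.

That conjecture holds for $\overline M_g$ with $g\le44$ [FedorchukMellit25], but it has recently been disproved in general [Ale26]. The effective cone of $\overline M_{0,n}$ is also known not to be polyhedral for large $n$ [CLTU23]. These results leave room for an answer to (0.1) that is infinite but explicit. We show that no answer can provide a test for membership.

Throughout, the ground field $k$ is algebraically closed of characteristic zero.

**0.2 Theorem.** *There is an $n_0$ with the following property. For each $g\ge0$ and each $n\ge n_0$, no algorithm decides whether a given divisor class on $\overline M_{g,n}$ is nef outside the boundary.*

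Here $g$ and $n$ are fixed, so the input is a vector of integers of fixed length. The theorem follows from a more precise statement.

**0.3 Theorem.** *Let $S$ be a recursively enumerable set of positive integers. There is an $n_S$ such that for all $g\ge0$ and $n\ge n_S$ there are divisors $D_0,D_1,D_2$ on $\overline M_{g,n}$ with*
$$D_0+mD_1+m^2D_2\in\operatorname{Nef}^\circ(\overline M_{g,n})\iff m\notin S$$
*for every positive integer $m$.*

**0.4 Corollary.** *For $n\ge n_0$ the cone $\operatorname{Nef}^\circ(\overline M_{g,n})$ is not semialgebraic, and its set of integral points is not recursively enumerable.*

Thus no sound, recursively axiomatized system proves all the valid inequalities. The cone is also universal in a geometric sense.

**0.5 Theorem.** *Let $X$ be a projective variety over $\overline{\mathbb Q}$. For some $n$ there is an injective linear map $N^1(X)_{\mathbb R}\to N^1(\overline M_{0,n})_{\mathbb R}$, defined over $\mathbb Q$, under which the preimage of $\operatorname{Nef}^\circ(\overline M_{0,n})$ is the nef cone of $X$.*

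Without marked points, the same phenomenon appears on the boundary.

**0.6 Corollary.** *For every sufficiently large $g$ there is a topological type $\Gamma$ of stable curves of genus $g$ such that no algorithm decides whether a divisor on $\overline M_g$ has non-negative degree on all families whose general member has type $\Gamma$.*

**Remark.** These results fall short of settling Mumford's problem itself. We do not control our divisors on curves contained in the boundary, and we do not prove that nefness on $\overline M_{g,n}$ is undecidable. We make no attempt to estimate $n_0$.

The source of the undecidability is a statement about heights over $K=\overline{k(T)}$. A *height function* is a rational linear combination of Weil heights of tuples of regular functions; see §1.

**0.7 Theorem.** *Let $S$ be as in (0.3). There are an affine scheme $W$ of finite type over $\mathbb Q$ and height functions $\Phi_0,\Phi_1,\Phi_2$ on $W$ such that, for every positive integer $m$, the inequality $\Phi_0+m\Phi_1+m^2\Phi_2\ge0$ holds on $W(K)$ iff $m\notin S$.*

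The difficulty in (0.7) is that the failure of an inequality is an open condition on heights, whereas integrality is an exact condition. We bridge the gap with two recurrences. The first has special solutions exactly when a parameter is a positive integer. It detects them provided that an error term is small compared with a power of the size of the solution. That requirement is not convex, and the second recurrence allows us to impose it by linear inequalities.

Several ingredients have precedents.

- The first recurrence is a discrete Painlevé II equation. Counting its confined poles is the method of [GRP91] and [Halburd17]. The link between the recurrence satisfied by the coefficients and the growth of degrees is from [RGWMK15].
- The second recurrence plays the part of Lesieutre's irrational divisor class that is negative on infinitely many curves [Lesieutre14]. See also [LesieutreOttem16].
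- The combination of a split projective bundle with the square of an elliptic curve goes back to [Cutkosky86].
- The passage to $M_{0,n}$ uses von Staudt's constructions, as in [Mnëv88]. It also uses the fibers of products of forgetful maps studied in [CastravetTevelev12].
- For the general theory of inequalities between heights over $K$, see [BenYaacovHrushovski22].

In §1 we fix notation and prove two elementary lemmas. The recurrences are analyzed in §2, and (0.7) is deduced in §3. In §4 we convert height functions into divisors on $\overline M_{0,n}$, and in §5 we pass to arbitrary genus. The remaining statements above are proved in §6.

## §1 Notation

Divisors have rational coefficients unless we say otherwise, and boundary classes are those of the moduli stack. On $\overline M_{0,n}$ we write $\pi_I$ for the map that remembers only the points labeled by $I$.

Let $K$ be an algebraic closure of $k(T)$. Any finite subset of $K$ lies in the function field $k(C)\supset k(T)$ of a smooth projective curve. A point $v\in C$, which we call a *place*, defines
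$$|x|_v=\exp\bigl(-\operatorname{ord}_v(x)/[k(C):k(T)]\bigr),\qquad \|x\|_v=\max(1,|x|_v).$$
The *height* of a point of $\mathbb P^r(K)$ is
$$h(x_0:\dots:x_r)=\sum_v\log\max_i|x_i|_v .$$
It does not depend on $C$, and it vanishes iff the point is *constant*, that is, defined over $k$. We put $h(x)=h(1:x)$. Every positive rational number is the height of some element of $K$.

A point $\xi\in M_{g,n}(K)$ gives a family of stable curves over such a curve $C$. We write $\deg_\xi D$ for the degree of $D$ on this family, divided by $[k(C):k(T)]$. Then $D$ is nef outside the boundary iff $\deg_\xi D\ge0$ for all $\xi\in M_{g,n}(K)$.

If $\xi=(0,x_1,\dots,x_r,\infty)$ is a point of $M_{0,r+2}(K)$, then by [Kapranov93] the $\psi$ class at the last point satisfies
$$\deg_\xi\psi_\infty=h(x_1:\dots:x_r).$$
In particular, for a four-element set $Q$ the degree of $\pi_Q^*(\text{point})$ is the height of the cross ratio of $Q$.

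Let $W$ be an affine scheme of finite type over $\mathbb Q$. A *height function* on $W$ is a $\mathbb Q$-linear combination of functions on $W(K)$ of the form $h(1:f_1:\dots:f_r)$, with $f_i\in\mathbb Q[W]$. An example is the number of common poles
$$\operatorname{cp}(f_1,\dots,f_r)=\sum_v\log\min_i\|f_i\|_v ,$$
since a minimum is an alternating sum of maxima over non-empty subsets.

**1.1 Lemma.**

1. *A divisor is nef outside the boundary iff its pullback under a forgetful map is.*
2. *Let $I_1,\dots,I_s$ be disjoint sets of labels and $D_i$ a real divisor on $\overline M_{0,I_i}$. Then $\sum\pi_{I_i}^*D_i$ is nef outside the boundary iff every $D_i$ is.*

*Proof.* Forgetful maps are surjective on $K$-points of the interiors, which gives (1). For (2), any point of $M_{0,I_i}(K)$ extends to a configuration of distinct points in which all the other points are constant. ∎

**1.2 Lemma.** *Let $U$ be a $k$-variety, and let $\alpha,\gamma$ be morphisms from $U$ to affine spaces. Suppose that $\alpha(\xi)$ is constant for every $\xi\in U(K)$ with $\gamma(\xi)$ constant. Then there is an $M$ such that*
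$$h(1:\alpha(\xi))\le M\,h(1:\gamma(\xi))\qquad\text{for all }\xi\in U(K).$$

*Proof.* By Noetherian induction we may take $U$ irreducible and prove the bound on a non-empty open set. Let $y$ be a coordinate of $\alpha$. If $y$ were transcendental over $k(\gamma)$, it would be non-constant on a curve in some fiber of $\gamma$. The generic point of that curve would contradict the hypothesis.

So there is a relation $\sum_{j\le d}c_j(\gamma)y^j=0$, where the $c_j$ are polynomials of degree at most $e$ and $c_d(\gamma)\ne0$. Wherever $c_d(\gamma)$ does not vanish we have $\|y\|_v\le\max_j|c_j/c_d|_v$ at every place. Hence $h(y)\le h(c_0:\dots:c_d)\le e\,h(1:\gamma)$. Now sum over the coordinates of $\alpha$. ∎

## §2 Two recurrences

We treat two cases together, indexed by $\mu\in\{2,3\}$. Let $t\in K$.

- For $\mu=2$, put $B=\{1,-1\}$ and $a_j=t-j$.
- For $\mu=3$, put $B=\{0,1,-1\}$, $a_0=1$, $a_1=t$ and $a_{j+1}=3a_j-a_{j-1}$.

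In both cases $a_j\in\mathbb Z+\mathbb Zt$ and $a_{j-1}+a_{j+1}=\mu a_j$. Let $F_j$ be the solution of the same linear recurrence with $F_0=0$ and $F_1=1$. Put $\phi(x)=\sum_{b\in B}1/(x-b)$.

A *state* is a triple $(t,x_0,x_1)\in K^3$. Its orbit is defined by
$$x_{j-1}+x_{j+1}=a_j\,\phi(x_j)\qquad(j\ge1),$$
and stops at the first $j\ge1$, if there is one, with $x_j\in B$. The state is *special of length $\ell$* if the orbit stops at $j=\ell$ and $a_\ell=0$. Its *degree* is then $e=h(x_{\ell-1})$.

For $x,y,a\in K$ and a place $v$, put
$$U_v(x,y,a)=\min\Bigl(\|x\|_v,\ \min_{b\in B}\bigl\|x\bigl((y-b)x-a\bigr)\bigr\|_v\Bigr),\qquad u(x,y,a)=\sum_v\log U_v(x,y,a).$$
Roughly, $u$ counts the poles of $x$ that do not cancel in $a\phi(y)-x$. We write $h_j=h(x_j)$ and attach to a state the numbers
$$\varepsilon=u(x_0,x_1,a_1)+u(x_1,x_0,a_0)+h(t),$$
$$c=h_0-h_1,\qquad \chi=3\operatorname{cp}(x_0,x_0x_1)-2h_0 .$$
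These are height functions on $\mathbb A^3$, and $\varepsilon\ge0$. Finally, put
$$\theta=\frac{3-\sqrt5}{2},\qquad d=\theta h_0-h_1 .$$

The two results of this section are the following.

**2.1 Proposition.**

1. *If $\mu=2$, $c>0$ and $72\,\varepsilon h_0^2<c^3$, then the state is special.*
2. *If $\mu=3$ and $d>8\varepsilon$, then the state is special.*

**2.2 Proposition.** *A special state of length $\ell$ and degree $e$ has $\varepsilon=0$ and $h_j=F_{\ell-j}e$ for $0\le j\le\ell$. Moreover:*

1. *If $\mu=2$, then $t=\ell$, $c=e$ and $h_0=\ell e$.*
2. *If $\mu=3$, then $d=\theta^\ell e$, $h_0\le\theta^{-\ell}e$ and $\chi\in\{0,\pm e,\pm2e\}$. If in addition $x_\ell=1$ and $\ell\equiv1\pmod4$, then $\chi=e$.*

*Special states exist with any length $\ell\ge1$, any $x_\ell\in B$ and any positive rational degree.*

Both rest on a local computation. We fix a place and drop it from the notation. For $y\notin B$ put $G(y)=\prod_{b\in B}\|1/(y-b)\|$. The sum of $\log G(y)$ over all places is $\mu h(y)$.

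**2.3 Lemma.** *Let $\alpha\ge1$ and $|a|\le\alpha$.*

1. *If $x\notin B$, $y+y'=a\phi(x)$ and $a'+a''=\mu a$, then $U(x,y',a'')\le\alpha\,U(x,y,a')$.*
2. *If $y\in B$ and $a\ne0$, then $\|x\|\le\alpha\,\|1/a\|\,U(x,y,a)$.*

*Now let $y\notin B$ and $x+x'=a\phi(y)$. Write $U=U(x,y,a)$ and $G=G(y)$.*

3. *We have $U(x',y,a)\le\alpha^3U$.*
4. *We have $\|x\|\,\|x'\|\le\alpha^2U^2G$.*
5. *If $|a|=U=1$, then $\|x\|\,\|x'\|=G$.*

*Proof.* (1) If $|x|\le1$, both values of $U$ equal $1$. Otherwise, for $b\in B$,
$$x\bigl((y-b)x-a'\bigr)+x\bigl((y'+b)x-a''\bigr)=a\bigl(x^2\phi(x)-\mu x\bigr)=a\sum_{\beta\in B}\frac{\beta x}{x-\beta}.$$
The right side has absolute value at most $\alpha$. Since $B=-B$, the claim follows.

(2) We may assume $|x|>\alpha$. Then $|(y-b)x-a|$ equals $|x|$ for $b\ne y$ and equals $|a|$ for $b=y$. So $U(x,y,a)\ge|x|\min(1,|a|)$.

For the remaining statements, note that at most one $b\in B$ satisfies $|y-b|<1$. If there is none, then $G=1$ and $|\phi(y)|\le1$. If there is one, put $z=y-b$. Then $G=1/|z|$ and $\phi(y)=1/z+r$ with $|r|\le1$, and we have
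$$w:=zx-a=z(ar-x'),\qquad w':=zx'-a=z(ar-x).$$

*First case: $\|x\|\le\alpha U$.* We have $\|x'\|\le\max(\|x\|,\alpha G)$, which gives (4). If $\|x'\|\le\alpha\|x\|$, then (3) is clear. Otherwise $|a\phi(y)|=|x'|>\alpha$, so $z$ is defined and $|zx'|=|a|$. Then
$$|x'w'|=|a|\,|ar-x|\le\alpha^2\|x\|\le\alpha^3U,$$
which gives (3). In (5) we take $\alpha=1$. Then $|x|\le1$ and $\|x'\|=\|\phi(y)\|=G$.

*Second case: $\|x\|>\alpha U$.* Then $U=\|x((y-b)x-a)\|$ for some $b$ with $|(y-b)x-a|<1$. Hence $|(y-b)x|\le\alpha<|x|$, so this $b$ is the one defining $z$. Thus
$$U=\|xw\|,\qquad |zx|\le\alpha,\qquad |zx'|\le\alpha .$$
The difference $x'w'-xw=zar(x'-x)$ has absolute value at most $\alpha^2$, which gives (3). Since $x'=ar-w/z$ and $|x|\le\alpha G$,
$$\|x\|\,\|x'\|\le\max(\alpha|x|,\ |xw|\,G)\le\alpha^2UG,$$
which gives (4). In (5) we have $|zx|=1$ and $|xw|\le1$, so $|x|=G$ and $|x'|\le1$. ∎

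Write $u_j^\pm=u(x_j,x_{j\pm1},a_{j\pm1})$ whenever this is defined.

**2.4 Lemma.** *Suppose the state is not special. If the orbit stops, put $h_j=0$ for all later $j$. Then*
$$h_{j-1}+h_{j+1}\le\mu h_j+8j\varepsilon\qquad\text{for all }j\ge1.$$

*Proof.* We apply (2.3) with $\alpha=\|t\|_v$ and sum over all places. If $x_j\notin B$, then (2.3.1) and (2.3.3) give
$$u_j^+\le u_j^-+h(t),\qquad u_{j+1}^-\le u_{j-1}^++3h(t).$$
By induction, $u_{j-1}^++u_j^-\le u_0^++u_1^-+4(j-1)h(t)$ whenever $x_j$ is defined. Therefore $2u_{j-1}^++2h(t)\le8j\varepsilon$.

If $x_j\notin B$, the inequality now follows from (2.3.4). If the orbit stops at $j$, then $a_j\ne0$ and $h_j=h_{j+1}=0$. In that case (2.3.2) gives
$$h_{j-1}\le h(t)+h(a_j)+u_{j-1}^+\le8j\varepsilon .$$
For later $j$ there is nothing to prove. ∎

*Proof of (2.1).* Suppose the state is not special, and apply (2.4).

(1) Summing the inequalities gives $h_j-h_{j+1}\ge c-4j(j+1)\varepsilon$. Let $J=\lceil2h_0/c\rceil$. Since $h_0\ge c$, we have $J\le3h_0/c$. For $j<J$,
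$$4j(j+1)\varepsilon\le36\,\varepsilon h_0^2/c^2<c/2 .$$
So $h_J<h_0-Jc/2\le0$, which is impossible.

(2) Put $d_j=\theta h_j-h_{j+1}$. Since $3-\theta=\theta^{-1}$, Lemma (2.4) says that $d_j\ge\theta^{-1}d_{j-1}-8j\varepsilon$. We have $\sum_{j\ge1}j\theta^j=\theta/(1-\theta)^2=1$, so
$$\theta^jd_j\ge d-8\varepsilon>0\qquad\text{for all }j.$$
Thus $d_j\to\infty$. But $d_j>0$ for all $j$ means that the $h_j$ decrease, so $d_j\le h_0$. This is a contradiction. ∎

*Proof of (2.2).* The equation $a_\ell=0$ forces $t\in\mathbb Q$. It also gives $a_{\ell-i}=F_ia_{\ell-1}$, so $a_0,\dots,a_{\ell-1}$ are non-zero constants. We may therefore use (2.3) with $\alpha=1$.

By definition $u_{\ell-1}^+=u_\ell^-=0$. Applying (2.3.1) and (2.3.3) in the backward direction gives $u_j^+=u_{j+1}^-=0$ for all $j<\ell$. Hence $\varepsilon=0$. By (2.3.5),
$$\|x_{j-1}\|_v\,\|x_{j+1}\|_v=G_v(x_j)\qquad(1\le j<\ell). \tag{2.5}$$
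So $h_{j-1}+h_{j+1}=\mu h_j$, and therefore $h_j=F_{\ell-j}e$.

The same argument proves existence. Choose $t$ with $a_\ell=0$, choose $x_\ell\in B$ and a non-constant $x_{\ell-1}$, and run the recurrence backwards. At each step $h_j=F_{\ell-j}e>0$, so $x_j\notin B$ and we can continue.

For $\mu=2$ we have $F_j=j$, which gives (1). For $\mu=3$ we have $F_j=(\theta^{-j}-\theta^j)/\sqrt5$, which gives the statements about $d$ and $h_0$.

It remains to compute $\chi$. For $j<\ell$ let $P_j$ be the sum of $\log\|x_j\|_v$ over the places with $|x_{j+1}|_v<1$, and put $P_\ell=0$. For $1\le j<\ell$, the sum $x_{j-1}+x_{j+1}$ vanishes at each pole of $x_j$. So in the definition of $P_j$ we may use $x_{j-1}$ in place of $x_{j+1}$. Summing the logarithm of (2.5) over the zeros of $x_j$ now gives $h_j=P_{j-1}+P_{j+1}$.

Hence the numbers $\chi_j=h_j-3P_j$ satisfy $\chi_{j-1}+\chi_{j+1}=0$. Also $\chi_\ell=0$, and $\chi_{\ell-1}$ equals $e$ if $x_\ell=\pm1$ and $-2e$ if $x_\ell=0$.

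Finally, $u_0^+=0$ shows that at each pole of $x_0$ there is a $b\in B$ with $|(x_1-b)x_0|\le1$. If $b=0$, then $x_0x_1$ has no pole there. Otherwise it has a pole of the same order as $x_0$. Thus $\operatorname{cp}(x_0,x_0x_1)=h_0-P_0$, and $\chi=\chi_0$. ∎

## §3 Height inequalities define the integers

In this section we prove (0.7). We first enlarge the class of conditions available to us.

Let $E$ be the elliptic curve $y^2=x^3+1$. The function $P\mapsto h(x(P))$, extended by $0$ at the origin, is twice the normalized degree of the map to $E$ defined by $P$. It is therefore a positive semidefinite quadratic form on $E(K)$. Write $\langle\ ,\ \rangle$ for the associated bilinear form, so that $\langle P,P\rangle=h(x(P))$.

Let $\mathcal E\subset E\times E$ be the affine open set where $P$, $Q$ and $P+Q$ are non-zero. Then $\langle P,P\rangle$, $\langle Q,Q\rangle$ and $\langle P,Q\rangle$ are height functions on $\mathcal E$.

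**3.1 Lemma.** *For real numbers $L,L',L''$ the following are equivalent.*

1. *$L'>0$, $L''>0$ and $L<\sqrt{L'L''}$.*
2. *There is a point $(P,Q)\in\mathcal E(K)$ with $\langle P,P\rangle<L'$, $\langle Q,Q\rangle<L''$ and $L<\langle P,Q\rangle$.*

*Proof.* That (2) implies (1) is the Cauchy–Schwarz inequality. Conversely, take $(P,Q)=(iR,jR)$ with $i,j\ge1$ and $\langle R,R\rangle=\tau$ a positive rational number. The triples $(i^2\tau,j^2\tau,ij\tau)$ are dense in the set of triples $(p,q,\sqrt{pq})$ with $p,q>0$. ∎

We call a condition of the form (3.1.1) on height functions *conic*. By the lemma, it can be replaced by three strict linear inequalities at the cost of a factor $\mathcal E$.

Now take a state with $\mu=2$ and a state with $\mu=3$, and mark the quantities of the second with a prime. Consider the conditions
$$0<\chi'<c,\qquad h_0<\sqrt{c\,h_0'},\qquad 72\varepsilon+8\varepsilon'<d'. \tag{3.2}$$
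For any height function $L$, the condition $L<d'$ is conic. Indeed, with $M=3h_0'-2h_1'-2L$ it reads $\sqrt5\,h_0'<M$. This says that $M>0$ and $h_0'<\sqrt{M\cdot M/5}$.

**3.3 Proposition.** *If (3.2) holds, then $t$ is a positive integer $\ell$, and*
$$h_0=\ell c,\qquad 0<d'<c/\ell^2 .$$
*Conversely, (3.2) has a solution with $t=\ell$ for every positive integer $\ell$.*

*Proof.* By (2.1.2) the second state is special, say of degree $e'$. Since $\chi'>0$, Proposition (2.2) gives $e'\le\chi'<c$ and $d'h_0'\le e'^2<c^2$. Therefore
$$72\,\varepsilon h_0^2\le d'h_0^2<d'h_0'\,c<c^3 .$$
By (2.1.1) the first state is special too. If its length is $\ell$, then $t=\ell$ and $h_0=\ell c$. The displayed inequality now gives $d'<c/\ell^2$.

Conversely, take the first state special of length $\ell$ and degree $2$. Take the second special of degree $1$ and large length $\ell'\equiv1\pmod4$, with last term $1$. Then $\varepsilon=\varepsilon'=0$, $\chi'=1$, $c=2$ and $d'>0$, while $h_0'=F_{\ell'}$ is as large as we please. ∎

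The next lemma merges finitely many inequalities into one.

**3.4 Lemma.** *Let $L_1,\dots,L_s$ be height functions on $W$. There is a height function $\Psi$ on $W\times\mathbb G_m^s$ such that*
$$\sup_{z\in(K^*)^s}\Psi(w,z)=\min_iL_i(w)\qquad\text{for all }w\in W(K).$$

*Proof.* After multiplying by a common positive integer, we may assume that the $L_i$ have integer coefficients. Heights add under Segre products. So we may write $L_i=h(\mathbf g)-h(\mathbf f_i)$, where $\mathbf g$ and the $\mathbf f_i$ are tuples of regular functions with first entry $1$. Put
$$\Psi=h(\mathbf g)-h(z_1\mathbf f_1:\dots:z_s\mathbf f_s).$$
Dividing the last tuple by $z_1$ shows that $\Psi$ is a height function. Omitting coordinates does not increase a height, so $\Psi\le L_i$ for each $i$.

Let $w$ be defined over $k(C)$, and let $M_i$ be the least common upper bound of the polar divisors of the entries of $\mathbf f_i(w)$. Choose a $\mathbb Q$-divisor $M$ on $C$ whose degree is slightly larger than $\max_i\deg M_i$. For $r$ large and divisible, Riemann–Roch gives non-zero functions $\zeta_i$ with
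$$\operatorname{div}\zeta_i+r(M-M_i)\ge0 .$$
Put $z_i=\zeta_i^{1/r}$. The poles of every entry of $z_i\mathbf f_i(w)$ are then bounded by the pullback of $M$. So $\Psi(w,z)$ is as close to $\min_iL_i(w)$ as we wish. ∎

*Proof of (0.7).* By the theorem of Davis, Putnam, Robinson and Matiyasevich [Davis73], there is a polynomial $F\in\mathbb Z[t_0,\dots,t_r]$ with the following property: $m\in S$ iff $F(m,\ell_1,\dots,\ell_r)=0$ for some positive integers $\ell_i$.

Take $r+1$ pairs of states, each subject to (3.2). Let $t_0,\dots,t_r$ be the parameters of their first members, and impose the equation $F(t_0,\dots,t_r)=0$. Add a point $(P,Q)\in\mathcal E$ and put $p=\langle P,P\rangle$. Impose also
$$p/4>0,\qquad |\langle P,Q\rangle-h_0|<p/4,\qquad 8\,|p-c|<d', \tag{3.5}$$
where $h_0$, $c$ and $d'$ belong to the pair with index $0$.

All these conditions are linear or conic. By (3.1) they become strict inequalities $L_1>0,\dots,L_s>0$ between height functions on an affine scheme $W'$, with $L_1=p/4$. Let $\Psi$ be the function on $W=W'\times\mathbb G_m^s$ given by (3.4), and define $\Phi_0,\Phi_1,\Phi_2$ by
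$$\Phi_0+m\Phi_1+m^2\Phi_2=\langle Q-mP,\,Q-mP\rangle-\Psi. \tag{3.6}$$

Suppose $m\in S$. By (3.3) we can satisfy all copies of (3.2) and the equation $F=0$ with $t_0=m$. Choose $P$ with $p=c$, and put $Q=mP$. Then (3.5) holds, so $\Psi>0$ for a suitable choice of the remaining coordinates. At this point (3.6) is negative.

Conversely, suppose (3.6) is negative at some point. Then $\Psi>0$, so all the conditions hold. By (3.3) the $t_i$ are positive integers, so $\ell=t_0$ lies in $S$. Moreover $|p-c|<c/(8\ell^2)$, so $|\ell p-h_0|<c/8<p/4$. With (3.5) this gives
$$|\langle P,Q\rangle-\ell p|<p/2 .$$
If $m\ne\ell$, then $|\langle P,Q-mP\rangle|>p/2$. By Cauchy–Schwarz,
$$\langle Q-mP,\,Q-mP\rangle>p/4\ge\Psi,$$
contrary to our assumption. Hence $m=\ell\in S$. ∎

## §4 From heights to divisors in genus zero

**4.1 Proposition.** *Let $\Phi_1,\dots,\Phi_s$ be height functions on an affine scheme $W$ of finite type over $\mathbb Q$. For some $n$ there are divisors $D_1,\dots,D_s$ on $\overline M_{0,n}$ such that, for all real $c_j\ge0$,*
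$$\sum c_jD_j\in\operatorname{Nef}^\circ(\overline M_{0,n})\iff\sum c_j\Phi_j\ge0\ \text{ on }W(K).$$

We first encode the equations of $W$ by harmonic quadruples. Suppose that $R=\mathbb Q[W]$ is a domain. Let $A\subset R\cup\{\infty\}$ be a finite set with at least five elements, among them $0,1,\infty$. A *basic quadruple* is a quadruple of distinct elements of $A$ of one of the forms
$$\Bigl(a,\,b;\ \frac{a+b}{2},\,\infty\Bigr),\qquad(1,\,a^2;\ a,\,-a).$$
Both have cross ratio $-1$.

We regard a point of $M_{0,A}(K)$ as an injection $\rho:A\to\mathbb P^1(K)$ fixing $0,1,\infty$. We call it *harmonic* if it takes every basic quadruple to a quadruple with cross ratio $-1$.

**4.2 Lemma.** *Given a finite set $A_0\subset R$, we can choose $A\supset A_0$ so that every harmonic $\rho$ agrees on $A_0$ with a ring homomorphism $R\to K$.*

*Proof.* A harmonic $\rho$ preserves the midpoint of $a$ and $b$ whenever all three lie in $A$; for $a=b$ this is trivial. Applying this to the pairs $(a,b)$ and $(0,a+b)$ gives $\rho(a+b)=\rho(a)+\rho(b)$, provided that $A$ contains the elements involved.

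In the same way $\rho(-a)=-\rho(a)$ and $\rho(a^2)=\rho(a)^2$. The last identity is trivial for $a\in\{0,\pm1\}$, and otherwise $1,a^2,a,-a$ are distinct.

Since $2ab=(a+b)^2-a^2-b^2$, any prescribed finite set of sums and products is respected once $A$ is large enough. Apply this to a finite presentation of $R$, and to expressions for the elements of $A_0$ in terms of the generators, with denominators cleared. ∎

A divisor can detect that a cross ratio is constant, but it does not see the value of the constant. The complete quadrangle supplies the value.

Call the images of $\mathbb P^1(k)$ under $\operatorname{PGL}_2(K)$ *circles*. Distinct points of $\mathbb P^1(K)$ lie on a circle iff their cross ratios are constant. The circles through $\infty$ are the affine lines of the $k$-vector space $K$, each together with $\infty$.

**4.3 Lemma.** *Let $a,b,c,d,w$ be distinct points of $\mathbb P^1(K)$. Consider four further distinct points $o,w',r,s$ such that each of the following sets lies on a circle:*
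$$\{o,a,b,c,d\},\quad\{o,c,w,w'\},\quad\{o,d,r,s\},$$
$$\{o,a,w,r\},\quad\{o,b,w',r\},\quad\{o,b,w,s\},\quad\{o,a,w',s\}.$$

1. *If such points exist, then either $(a,b;c,d)=-1$ or $w$ lies on the circle through $a,b,c,d$.*
2. *If $(a,b;c,d)=-1$, then such points exist and can be chosen outside any given finite set.*

*Proof.* (1) Move $o$ to $\infty$, so that the conditions become collinearities in the $k$-vector space $K$. Suppose $w$ is off the line $ab$. Then all the points lie in one plane, and $w,w',r,s$ form a complete quadrangle. Two pairs of its opposite sides meet at $a$ and at $b$, and the third pair cuts the line $ab$ at $c$ and $d$. So $(a,b;c,d)=-1$.

(2) Choose $o$ general on the circle through $a,b,c,d$, and move it to $\infty$. If $w$ is on the line $ab$, choose $w',r,s$ general on that line.

Otherwise choose $w'$ general on the line $cw$, and put $r=aw\cap bw'$ and $s=bw\cap aw'$. These are the images of $w'$ under two perspectivities, so they are finite and avoid any given finite set. The line $rs$ passes through the harmonic conjugate of $c$, which is $d$. ∎

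*Proof of (4.1).* Suppose first that $W$ is integral. Let $A_0$ be the set of regular functions occurring in the $\Phi_j$, and choose $A$ by (4.2).

For each basic quadruple $(a,b;c,d)$, and each element $w$ of $A$ outside it, introduce four new labels $o,w',r,s$. Let $n$ be the total number of labels. Let $\mathcal Q$ be the collection of all four-element subsets of the sets listed in (4.3), for all these choices. Put
$$N=\sum_{Q\in\mathcal Q}\pi_Q^*(\text{point}).$$

In $\Phi_j$ replace each term $h(1:f_1:\dots:f_r)$ by $\pi_I^*\psi_\infty$, where $I=\{0,1,f_1,\dots,f_r,\infty\}\subset A$. Call the resulting divisor $D_j'$.

For $\xi\in M_{0,n}(K)$ let $\rho_\xi$ be its image in $M_{0,A}(K)$. Let $Z\subset M_{0,n}$ be the closed set where $\rho_\xi$ is harmonic. We make three observations.

(a) If $\xi\in Z(K)$, then by (4.2) there is a point $y\in W(K)$ with $\deg_\xi D_j'=\Phi_j(y)$ for all $j$.

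(b) There is an integer $M>0$ such that $|\deg_\xi D_j'|\le M\deg_\xi N$ for all $j$ and all $\xi\notin Z(K)$. To see this, suppose that $\xi\notin Z(K)$ and that the cross ratios of all $Q\in\mathcal Q$ are constant. Some basic quadruple fails to be harmonic. By (4.3.1), applied to each $w$, the whole of $\rho_\xi(A)$ lies on one circle. So $\rho_\xi$ is constant. Now apply (1.2) on $M_{0,n}\setminus Z$, taking for $\alpha$ the coordinates of $\rho_\xi$ and for $\gamma$ these cross ratios.

(c) Let $W^\circ\subset W$ be the non-empty open set where the elements of $A$ take distinct values. For each $y\in W^\circ(K)$, repeated use of (4.3.2) gives a point $\xi$ with $\deg_\xi N=0$ and $\deg_\xi D_j'=\Phi_j(y)$ for all $j$.

Put $D_j=D_j'+MN$. Since $N$ is nef, (a) and (b) show that $\sum c_jD_j$ is nef outside the boundary if $\sum c_j\Phi_j\ge0$ on $W(K)$. Conversely, if it is nef outside the boundary, then $\sum c_j\Phi_j\ge0$ on $W^\circ(K)$ by (c).

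For general $W$, Noetherian induction gives finitely many integral closed subschemes $W_i$ such that the sets $W_i^\circ$ cover $W$. Carry out the construction for each $W_i$, on disjoint sets of labels, and add the pullbacks of the resulting divisors. The proposition follows from (1.1.2). ∎

## §5 From genus zero to genus $g$

**5.1 Proposition.** *Let $g\ge1$, and let $D_1,\dots,D_s$ be divisors on $\overline M_{0,n}$. There are divisors $\widetilde D_1,\dots,\widetilde D_s$ on $\overline M_{g,2n-1}$ such that, for all real $c_j\ge0$, the divisor $\sum c_j\widetilde D_j$ is nef outside the boundary iff $\sum c_jD_j$ is.*

Label the marked points $w$ and $p_i,q_i$ for $1\le i<n$. Let $V_i\subset M_{g,2n-1}$ be the locus where $p_i+q_i\sim2w$, and put $V=\bigcap V_i$.

A curve in $V$ carries a function $x$ of degree $2$ with a double pole at $w$. The values $x_i=x(p_i)=x(q_i)$ are distinct. So we obtain a morphism
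$$\sigma:V\to M_{0,n},\qquad\sigma=(x_1,\dots,x_{n-1},\infty).$$

Call a set $J$ of labels *thin* if it omits $w$ and contains at most one point of each pair $\{p_i,q_i\}$. Call it *allowed* if it is thin, is one of these pairs, or is the set of all labels. In the last case we write $\delta_{0,J}=\delta_{\rm all}$. Let $\partial'$ be the sum of all boundary divisors other than the $\delta_{0,J}$ with $J$ allowed.

The boundary divisors of $\overline M_{0,n}$ are the $\delta_I$ with $I\subset\{1,\dots,n-1\}$ and $2\le|I|\le n-2$. Put
$$\delta_I^\sharp=\tfrac12\sum_J\delta_{0,J},$$
where $J$ runs over the thin sets whose set of indices is $I$.

**5.2 Lemma.** *There is an $M$ such that*
$$|\deg_\xi\delta_I^\sharp-\deg_{\sigma(\xi)}\delta_I|\le M\deg_\xi\partial'\qquad\text{for all }\xi\in V(K).$$

*Proof.* After passing to a finite cover of $V$, choose a normal projective compactification $\overline V$ that carries a stable family and on which $\sigma$ extends. It suffices to show that the divisor $\delta_I^\sharp-\sigma^*\delta_I$ on $\overline V$ is supported on $\partial'$. For then it lies between $-M\partial'$ and $M\partial'$ for some $M$.

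We work over the completed strict henselization of the local ring of a prime divisor not contained in $\partial'$. The underlying curve has smooth reduction, and we may normalize $x$ so that it extends to a double cover of $\mathbb P^1$.

The multiplicity of $\delta_{0,J}$ is the length of the edge that cuts off $J$ in the tree of discs spanned by the marked points. It is zero unless $J$ is allowed. The multiplicity of $\delta_I$ has the same description in terms of the $x_i$.

Suppose that no other marked point specializes to $w$. A residue disc of $\mathbb A^1$ containing two of the $x_i$ contains no branch point, since otherwise its preimage would cut off a set that is not allowed. Its preimage therefore consists of two discs, each mapped isometrically. So the edge cutting off $I$ lifts to two edges of the same length, and these account for all thin sets over $I$.

Suppose that some other marked point specializes to $w$. Take a coordinate $z$ at $w$ with $z^2=1/x$. The only allowed set containing $w$ is the full set, so all the $z(p_i)=-z(q_i)$ have the same valuation. After rescaling $z$ they are units. The map $z\mapsto z^{-2}$ is an isometry on each residue disc of units, and we conclude as before. ∎

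**5.3 Lemma.** *There is a divisor $N$ on $\overline M_{g,2n-1}$ with the following properties, for $\xi\in M_{g,2n-1}(K)$.*

1. *$\deg_\xi N\ge\deg_\xi\partial'\ge0$.*
2. *If $\xi\in V(K)$, the underlying curve with its point $w$ is constant, and $\deg_\xi\partial'=0$, then $\deg_\xi N=0$.*
3. *For each divisor $H$ there is an $M$ such that $|\deg_\xi H|\le M\deg_\xi N$ for all $\xi\notin V(K)$.*

*Proof.* Let $f:\overline M_{g,2n-1}\to\overline M_{g,1}$ remember only $w$, and let $A$ be the pullback of an ample class. We use the following observation three times. If $L$ is a line bundle and $f^*f_*L\to L$ is surjective on an open set $U$, then $L+mA$ has non-negative degree on $U(K)$ for large $m$. This follows from Serre's theorem, after base change to a projective scheme that is finite and surjective over $\overline M_{g,1}$.

The class of $p_i+q_i-2w$ defines a morphism from $f^{-1}(M_{g,1})$ to the universal Jacobian, and this morphism sends $\delta_{\rm all}$ to the zero section. Choose a line bundle on the universal Jacobian that is relatively generated, and remains so after tensoring with the ideal of the zero section. Let $\Theta_i$ be any extension of its pullback to $\overline M_{g,2n-1}$.

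Then $\Theta_i$ is relatively generated on the interior, and $\Theta_i-\delta_{\rm all}$ is relatively generated on the interior minus $V_i$. So for large $m$,
$$\deg_\xi(\Theta_i+mA)\ge0\ \text{ for all }\xi,\qquad\deg_\xi(\Theta_i+mA)\ge\deg_\xi\delta_{\rm all}\ \text{ for }\xi\notin V_i(K).$$
Put
$$N=\partial'+A+\sum_i(\Theta_i+mA).$$
Property (1) is clear. In (2) the family lies in a single fiber of $f$ and has constant image in the Jacobian, so every term has degree zero.

For (3), consider the birational map $\beta$ from $f^{-1}(M_{g,1})$ to the $(2n-2)$-fold fiber power of the universal curve. It is an isomorphism on the interior. On the fiber power, the sum of the divisors where a point equals $w$ is relatively ample. Its pullback is the restriction of
$$\Delta=\sum_{j\ne w}\ \sum_{J\ni j,w}\delta_{0,J},\qquad\text{and}\qquad\Delta\le(2n-2)(\delta_{\rm all}+\partial').$$

We may assume that $H$ is integral. Twisting the coherent sheaves $\beta_*\mathcal O(\pm H)$ shows that $r\Delta\pm H$ is relatively generated on the interior for large $r$. So $|\deg_\xi H|$ is at most a constant times $\deg_\xi(\delta_{\rm all}+\partial'+A)$. For $\xi\notin V(K)$ this last degree is at most $\deg_\xi N$. ∎

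*Proof of (5.1).* Write $D_j$ as a combination of the $\delta_I$, and let $D_j^\sharp$ be the same combination of the $\delta_I^\sharp$. Put $\widetilde D_j=D_j^\sharp+MN$ with $M$ large. By (5.2) and (5.3),
$$\deg_\xi\widetilde D_j\ge0\ \text{ for }\xi\notin V(K),\qquad\deg_\xi\widetilde D_j\ge\deg_{\sigma(\xi)}D_j\ \text{ for }\xi\in V(K).$$
So $\sum c_j\widetilde D_j$ is nef outside the boundary if $\sum c_jD_j$ is.

Conversely, let $\eta=(y_1,\dots,y_{n-1},\infty)\in M_{0,n}(K)$. Choose a non-empty finite set of places containing all poles of the $y_i$ and all zeros of their differences. Choose $X\in K$ with a pole at each of these places, of higher order than that of any $y_i$.

Fix a double cover $x$ of $\mathbb P^1$ of genus $g$, defined over $k$ and ramified at a point $w$ over $\infty$. Let $p_i,q_i$ be the two points over $X+y_i$. This gives $\xi\in V(K)$ with $\sigma(\xi)=\eta$.

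At a pole of $X$, all the points approach $w$ at the same rate, and every smaller cluster is thin. At any other place the $X+y_i$ have distinct finite reductions, so the only possible clusters are pairs $\{p_i,q_i\}$. Hence $\deg_\xi\partial'=0$.

By (5.2) and (5.3.2), $\deg_\xi\widetilde D_j=\deg_\eta D_j$ for all $j$. This proves the converse. ∎

## §6 Proofs of the main results and remaining questions

*Proof of (0.3).* Apply (4.1) to the three height functions of (0.7), with coefficients $1,m,m^2$. This proves the statement for $g=0$ and one value of $n$. By (5.1) it holds for every $g\ge1$ with $2n-1$ marked points. By (1.1.1) it then holds for all larger numbers of points. Multiplying by a common positive integer makes the divisors integral. ∎

*Proof of (0.2) and (0.4).* Take for $S$ a recursively enumerable set that is not recursive, and put $n_0=n_S$. By (0.3), an algorithm for membership in the cone would decide $S$. An enumeration of the integral points of the cone would enumerate the complement of $S$, which is also impossible.

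If the cone were semialgebraic, the real $m$ for which $D_0+mD_1+m^2D_2$ lies in it would form a finite union of intervals. Then $S$ would be finite or cofinite. ∎

*Proof of (0.5).* Choose line bundles $L_1,\dots,L_s$ whose classes form a basis of $N^1(X)_{\mathbb Q}$ and span a cone containing the nef cone. For example, take multiples of the basis dual to a basis of effective curve classes. Write each $L_j$ as a difference of very ample line bundles.

All these data are defined over a number field, so we may regard $X$ as a scheme over $\mathbb Q$. Cover it by finitely many affine open sets, on each of which every one of the very ample bundles has a nowhere vanishing coordinate section. Let $W$ be their disjoint union.

The normalized degree of $L_j$ is then a height function $\Phi_j$ on $W$. Nefness is unchanged by conjugation and by extension of the ground field. So $\sum c_j\Phi_j\ge0$ on $W(K)$ iff $\sum c_jL_j$ is nef.

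Take the divisors $D_j$ of (4.1), and adjoin disjoint four-element sets $Q_1,\dots,Q_s$ of new labels. Send $L_j$ to the sum of the pullback of $D_j$ and $\pi_{Q_j}^*(\text{point})$. This map is injective, as one sees by moving only the points of $Q_j$. By (1.1.2), the image of $\sum c_jL_j$ is nef outside the boundary iff all $c_j\ge0$ and $\sum c_jD_j$ is nef outside the boundary. By (4.1) this holds iff $\sum c_jL_j$ is nef. ∎

*Proof of (0.6).* We glue on tails of very different genera, as suggested in the remark after (0.8) of [GibneyKeelMorrison02]. Let $n=n_0$ and $g\ge2^n$. Put $g_i=2^{i-1}$ for $i<n$, and $g_n=g-\sum_{i<n}g_i$.

For each $i$ fix a one-pointed stable curve of genus $g_i$ with no disconnecting node, all of whose components are rational with three special points. Such curves have no moduli. Attaching them defines a map $\overline M_{0,n}\to\overline M_g$ that takes $M_{0,n}$ onto the locus of curves of one topological type $\Gamma$.

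Let $I\subset\{1,\dots,n-1\}$ with $2\le|I|\le n-2$, and put $g(I)=\sum_{i\in I}g_i$. By uniqueness of binary expansions, $\delta_{g(I)}$ pulls back to $\delta_I$. So every divisor on $\overline M_{0,n}$ is the pullback of an explicit divisor on $\overline M_g$. The latter has non-negative degree on all families of generic type $\Gamma$ iff the former is nef outside the boundary. Now apply (0.2). ∎

We end with the question that our method does not reach.

**6.1 Question.** *Is there an algorithm that decides whether a divisor on $\overline M_{0,n}$ is nef?*

The obstacle first appears in (3.4). The torus used there compactifies to a projective space. At its coordinate points $\Psi$ becomes an individual $L_i$, so it is no longer bounded by their minimum. Our inequalities therefore do not extend to the compactification.

Characteristic zero is used in an essential way in (3.3), where the length of an orbit is recovered as an element of $k$. We do not know whether (0.2) holds in positive characteristic.
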